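\documentclass{amsart}

\usepackage{amssymb, amsthm, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\kk}{{\mathbf{k}}}
\newcommand{\one}{{\mathbf{1}}}
\newcommand{\LL}{{\mathcal{L}}}
\newcommand{\Fil}{{\mathcal{F}}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Finite Chevalley groups and free loop spaces]{On the cohomology rings of finite Chevalley groups and free loop spaces}
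\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mod $\ell$ cohomology of a finite Chevalley group $G(\F_q)$ is isomorphic, as an algebra and compatibly with the Steenrod operations, to that of the free loop space of the classifying space of $G$, as soon as $q-1$ is divisible by an explicit power of $\ell$. This establishes Tezuka's conjecture, with a larger modulus, for all connected reductive groups and all primes. The general results known so far were additive or held up to a filtration. The modulus for the ring isomorphism is at most cubic in the rank, and we show that it has to grow at least linearly. For the additive isomorphism we obtain a linear modulus, which is optimal up to a constant factor. The ring isomorphism is multiplication by a group-like element of an open Frobenius algebra, and the method applies to the twisted loop spaces of any connected $\ell$-compact group.
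\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many works have compared the cohomology of finite groups of Lie type with that of loop groups. Let $G$ be a split connected reductive group over $\Z$ with compact form $K$, and let $\LL BK$ be the free loop space of $BK$. Quillen's computations \cite{Q72} show in many cases that
\begin{equation}\label{tez}
H^*(G(\F_q);\F_\ell)\cong H^*(\LL BK;\F_\ell),
\end{equation}
although the two spaces are not related by any map inducing this isomorphism. Tezuka \cite{Tez} asked whether \eqref{tez} is always an isomorphism of rings when $q\equiv 1 \bmod \ell$ (mod $4$ if $\ell=2$). His note is written for simply connected groups, and the conjecture is stated for all connected groups in \cite{Kam,GL}. Ring isomorphisms have been obtained where both sides can be computed, see for instance \cite{KK,Kaj} and the references in \cite{GL}.

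Two general results are known. Kameko \cite{Kam} proved \eqref{tez} for graded vector spaces when $q$ is a sufficiently divisible power of a prime. For semisimple $G$, Grodal and Lahtinen \cite{GL} made the left hand side a module over the Chataur--Menichi string algebra \cite{CM} on the right hand side. They showed that it is free of rank one exactly when a certain fundamental class is nonzero, and that this happens whenever $q-1$ is divisible by a high power of $\ell$. In that case they obtain an isomorphism between the \emph{associated graded} rings for the Serre filtrations. As far as we know, an isomorphism between the rings themselves was not known for $E_8$ at the primes $2$, $3$ and $5$ for any value of $q$.

In this paper we prove the ring isomorphism for every $G$ and every $\ell$ under a stronger congruence. Let $r$ be the rank and $d$ the dimension of $G$, and let $b$, $c$ and $c'$ be the least powers of $\ell$ greater than $r$, $2d$ and $\ell d$ respectively. Our main result (Theorem \ref{main}) says that \eqref{tez} holds
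\begin{itemize}
\item as $H^*(BK)$-modules if $q\equiv 1 \bmod 2b$,
\item as $H^*(BK)$-algebras if $q\equiv 1\bmod 2bc$,
\item as $H^*(BK)$-algebras with Steenrod operations if $q\equiv 1\bmod 2bc'$.
\end{itemize}
Neither side is computed. The multiplicative part of the argument (Section 3) applies to any simply connected space whose loop space has finite dimensional homology, so it also covers twisted groups and exotic $\ell$-compact groups.

In Section 5 we show that a modulus of this kind is the right hypothesis. For $G=SL_n/\mu_\ell$ with $n$ a power of $\ell$, the Betti numbers in \eqref{tez} differ if $q\equiv1\bmod \ell$ and $q\not\equiv 1\bmod n/\ell$. So no modulus independent of $G$ can work, and in particular $\ell$ does not. For groups of large rank $r$, the least modulus which gives a ring isomorphism for all of them lies between $r/\ell^2$ and $16\ell^2r^3$.

The point of view resembles that of Abbaspour \cite{Ab}. He writes string operations on Hochschild chains using only the coproduct $\delta$ of an open Frobenius algebra, and discards the scalar product. We do the same for the fibrewise cochains of a twisted loop space over $BK$. The coproduct then tells us when string multiplication by a class $x$ respects cup products: it is enough that $\delta(x)=x\otimes x$. We first construct a class $x$ from the diagonal and Euler classes, namely $\delta(1)$ for the maximal torus and its product $\sum 1'1''$ for the quotient of $K$ by the normalizer of that torus. We then show that a suitable string power of $x$ satisfies this equation. String multiplication as a means of comparing the two sides of \eqref{tez} is due to Grodal and Lahtinen. We also use the Becker--Gottlieb transfer \cite{BG}, polynomial cochains as in Passi's book \cite{Pas}, and Conlon induction in the manner of Webb \cite{We}.

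We do not determine the least modulus for a given group such as $E_8$, and for rings a gap remains between linear and cubic growth. The groups of Section 5 are not simply connected.

Throughout this paper $\ell$ is a prime, $\kk=\F_\ell$, and (co)homology has coefficients in $\kk$ unless others are shown. Prime powers $q$ are prime to $\ell$. Congruences on $q$ are read in $\Z_\ell$, so the factor $2$ above matters only for $\ell=2$. The appendix collects our conventions on local systems.

\section{Open Frobenius algebras and homological sections}

Let $X$ be a connected space and $D(X)$ the category of local systems of chain complexes on $X$, with unit $\one$. For a map $p:P\to X$ let $M(P)\in D(X)$ be the system of chains on the homotopy fibres. It is a coalgebra, with diagonal $\Delta:M(P)\to M(P)\otimes M(P)$ and counit $\epsilon:M(P)\to\one$.

If $p$ is a bundle of closed oriented $m$-manifolds, Poincar\'e duality identifies $M(P)$ with $A[m]$, where $A$ is the algebra of fibrewise cochains. Then $\Delta$ becomes a coproduct $\delta$ of degree $m$ on $A$ which is a map of $A$-bimodules. Thus $A$ is a family of open Frobenius algebras in the sense of \cite{Ab}. The element $\delta(1)=\sum 1'\otimes 1''$ is the class of the diagonal, and $\sum 1'1''$ is the Euler class of the vertical tangent bundle. The following definition uses the coproduct and no scalar product, so it makes sense for every $p$.

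\begin{definition}
A \emph{homological section} of $P\to X$ is a morphism $s:\one\to M(P)$ with $\epsilon s=\id$. It is \emph{group-like} if
$$
\Delta s=s\otimes s.
$$
It is \emph{cyclically group-like} if $\Delta_\ell\, s=s^{\otimes \ell}$ in $D(X\times BC_\ell)$. Here $\Delta_\ell:M(P)\to M(P)^{\otimes\ell}$ is the $\ell$-fold diagonal, and the cyclic group $C_\ell$ permutes the factors.
\end{definition}

\noindent\textbf{Example 1:} An actual section of $p$, such as the inclusion of the constant loops in $\LL X$, gives a homological section with both properties.

\medskip
\noindent\textbf{Example 2:} Let $p$ be a bundle of closed $m$-manifolds and $o$ the orientation system of its vertical tangent bundle. By duality, a homological section is a class $x\in H^m(P;o)$ whose integral along the fibre is $1$. In the oriented case it is group-like when $\delta(x)=x\otimes x$.

\begin{proposition}\label{basic}
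\begin{enumerate}
\item If $Q\to P$ and $P\to X$ have homological sections, so does $Q\to X$.
\item If $Q\to P$ is a map over $X$ and $Q\to X$ has a homological section, so does $P\to X$.
\item A map with $\kk$-acyclic homotopy fibre has a homological section.
\item A bundle of closed manifolds whose fibre has Euler characteristic prime to $\ell$ has a homological section.
\end{enumerate}
\end{proposition}

\begin{proof}
1) Pushing the section of $Q\to P$ forward along $p$ gives a morphism $M(P)\to M(Q)$ in $D(X)$ compatible with the counits. Compose it with the section of $p$.

2) The morphism $M(Q)\to M(P)$ is compatible with the counits.

3) The counit is an equivalence.

4) The Euler class integrates to the Euler characteristic, so a multiple of it is a class as in Example 2. This is the transfer of \cite{BG}.
\end{proof}

We now recall the twisted loop spaces. Let $X$ be simply connected and $\sigma:X\to X$ a homotopy equivalence. The space $X^{h\sigma}$ consists of the paths from a point $x$ to $\sigma(x)$, and it maps to $X$ by taking the initial point. For $\sigma=\id$ it is $\LL X$.

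Let $Y$ be the mapping torus of $\sigma$. For $x\in X\subset Y$ the components of $\Omega_xY$ are indexed by the degree $n\in\Z$ of a loop. Let $P_n\to X$ be the fibration whose fibre at $x$ is the $n$-th component. Lifting loops to the infinite cyclic cover of $Y$ gives equivalences over $X$
$$
P_n\simeq X^{h\sigma^n},\qquad P_0\simeq\LL X .
$$
Concatenation makes $\coprod_nP_n$ an instance of the following notion.

\begin{definition}
A \emph{graded bundle of groups} over $X'$ is a group object $Q=\coprod_{n\in\Z}Q_n$ in spaces over $X'$ such that the product sends $Q_n\times_{X'}Q_m$ to $Q_{n+m}$ and each $Q_n\to X'$ has connected fibres. We write $t$ for the class of a point in the fibre of $Q_1$. It is an invertible element of the Pontryagin ring of the fibre of $Q$.
\end{definition}

The products $\mu:M(Q_n)\otimes M(Q_m)\to M(Q_{n+m})$ make
$$
B(Q)=\bigoplus_{n\in\Z}H^0(X';M(Q_n))
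$$
an associative $\kk$-algebra. A product of homological sections is a homological section, and a homological section of $Q_n$ restricts to $t^n$ on each fibre.

\section{Algebra structure on the cohomology of twisted loop spaces}

We keep $X$, $\sigma$ and $P_n$ as above and write $M_n=M(P_n)$. A homological section $s$ of $P_n$ defines a morphism
$$
\phi_s=\mu\circ(\id\otimes s):M_0\longrightarrow M_n,
$$
and hence a map $\phi_s^*:H^*(X^{h\sigma^n})\to H^*(\LL X)$.

\begin{proposition}\label{phi}
\begin{enumerate}
\item $\phi_s^*$ is an isomorphism of $H^*(X)$-modules and preserves $1$.
\item If $s$ is group-like, then $\phi_s^*$ is an isomorphism of algebras.
\item If $s$ is cyclically group-like, then $\phi_s^*$ commutes with the Steenrod operations.
\item If $P_1$ has a homological section, then $t$ is central in $H_*(\Omega Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
1) On the homology of a fibre, $\phi_s$ is right multiplication by the unit $t^n$. So $\phi_s$ is an equivalence. Since $\epsilon\mu=\epsilon\otimes\epsilon$, we have $\epsilon\phi_s=\epsilon$.

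2) The product $\mu$ is induced by a map of spaces over $X$, so it commutes with the diagonals. Together with $\Delta s=s\otimes s$ this gives $\Delta\phi_s=(\phi_s\otimes\phi_s)\Delta$. For classes $f,g$, regarded as morphisms from $M_n$ to shifts of $\one$, we get
$$
\phi_s^*(f\cup g)=(f\otimes g)\Delta\phi_s=(f\phi_s\otimes g\phi_s)\Delta=\phi_s^*f\cup\phi_s^*g .
$$

3) In the same way $\Delta_\ell\phi_s=\phi_s^{\otimes\ell}\Delta_\ell$ in $D(X\times BC_\ell)$. Hence $\phi_s^*\otimes\id$ sends the total power $f^{\otimes\ell}\Delta_\ell\in H^*(P_n)\otimes H^*(BC_\ell)$ to the total power of $\phi_s^*f$. The Steenrod operations are its K\"unneth components.

4) The holonomy action of $\Omega X$ on the fibre of $P_1$ is conjugation. A homological section is a morphism of $C_*(\Omega X)$-modules out of the trivial module. So $t$ is invariant under the adjoint action of the Hopf algebra $H_*(\Omega X)$, that is $\sum y'\,t\,S(y'')=\epsilon(y)t$, where $S$ is the antipode. Then
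$$
yt=\sum y'\,t\,S(y'')\,y'''=ty .
$$
As $H_*(\Omega Y)$ is generated by $H_*(\Omega X)$ and $t^{\pm1}$, the class $t$ is central.
\end{proof}

A homological section need not be group-like. For $X=BS^1$ completed at $2$ and $\sigma$ of degree $3$, the space $P_1=B\Z/2$ has a homological section, given by the generator of $H^1$, but its cohomology ring is not that of $S^1\times BS^1$. The defect disappears after taking powers, because of the following uniqueness statement.

\begin{lemma}\label{power}
Let $Q$ be a graded bundle of groups over a connected space $X'$. Assume that the homology of its fibre vanishes above degree $m$, and that $t$ is central in it. Let $u$ and $v$ be homological sections of $Q_1$. Then $u^c=v^c$ in $B(Q)$ for every power $c>m$ of $\ell$.
\end{lemma}

\begin{proof}
Let $\Fil^j\subset B(Q)$ be the sum over $n$ of the images of
$$
H^0(X';\tau_{\geq j}M(Q_n))\longrightarrow H^0(X';M(Q_n)).
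$$
Then $\Fil^0=B(Q)$, $\Fil^i\Fil^j\subset\Fil^{i+j}$ and $\Fil^j=0$ for $j>m$. Since the fibres of $Q_1$ are connected, $\tau_{\geq1}M(Q_1)$ is the fibre of $\epsilon$. Therefore $v-u\in\Fil^1$.

Left and right multiplication by $u$ are morphisms $M(Q_n)\to M(Q_{n+1})$. On the homology of the fibres they are left and right multiplication by $t$, so their difference induces zero there. By (4) of the appendix, this difference carries $\tau_{\geq j}$ into $\tau_{\geq j+1}$. Thus
\begin{equation}\label{ad}
\ad(u)(\Fil^j)\subset\Fil^{j+1}.
\end{equation}

We show by induction that $v^a-u^a\in\Fil^a$ for every power $a$ of $\ell$. Put $\xi=v^a-u^a\in \Fil^a$. In characteristic $\ell$ we have $\ad(u^a)=\ad(u)^a$, so $\ad(u^a)$ raises the filtration by $a$ by \eqref{ad}. So does $\ad(\xi)$. Jacobson's formula \cite[V.7]{Jac} reads
$$
v^{a\ell}=(u^a+\xi)^\ell=u^{a\ell}+\xi^\ell+\lambda ,
$$
where $\lambda$ is a linear combination of elements obtained from $[u^a,\xi]\in\Fil^{2a}$ by applying $\ell-2$ operators, each equal to $\ad(u^a)$ or $\ad(\xi)$. Both $\xi^\ell$ and $\lambda$ lie in $\Fil^{a\ell}$, which completes the induction. For $a=c$ we get $v^c-u^c\in\Fil^c=0$.
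\end{proof}

\begin{theorem}\label{general}
Let $X$ be a simply connected space such that $H_*(\Omega X)$ is finite dimensional and vanishes above degree $d$.
\begin{enumerate}
\item Let $\sigma$ be a self-equivalence such that $X^{h\sigma}\to X$ has a homological section, and let $c$ be a power of $\ell$. If $c>2d$, then
$$
H^*(X^{h\sigma^c})\cong H^*(\LL X)
$$
as $H^*(X)$-algebras. If $c>\ell d$, the isomorphism can be chosen to commute with the Steenrod operations.
\item There is an integer $\nu\geq 1$, depending only on the graded vector space $H_*(\Omega X)$, such that for every self-equivalence $\sigma$ there is an isomorphism of $H^*(X)$-algebras $H^*(X^{h\sigma^\nu})\cong H^*(\LL X)$ commuting with the Steenrod operations.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $s$ be a homological section of $P_1$. By Proposition \ref{phi}(4), $t$ is central in $H_*(\Omega Y)$.

\subsubsection*{Cup products:} Put $Q_n=P_n\times_XP_n$. This is a graded bundle of groups over $X$. The homology of its fibre vanishes above degree $2d$, and its point class $t\otimes t$ is central. Both $\Delta s$ and $s\otimes s$ are homological sections of $Q_1$. The diagonal is a homomorphism, so $(\Delta s)^c=\Delta(s^c)$. Also $(s\otimes s)^c=s^c\otimes s^c$. For $c>2d$, Lemma \ref{power} gives
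$$
\Delta(s^c)=s^c\otimes s^c .
$$
Thus $s^c$ is a group-like section of $P_c$, and Proposition \ref{phi}(2) applies.

\subsubsection*{Steenrod operations:} Now let $Q_n$ be the Borel construction of the $C_\ell$-action on the $\ell$-fold fibre product $P_n\times_X\dots\times_XP_n$. The action is by automorphisms, so this is a graded bundle of groups over $X\times BC_\ell$. We have $M(Q_n)=M_n^{\otimes\ell}$, the homology of the fibre vanishes above degree $\ell d$, and $t^{\otimes \ell}$ is central. Apply Lemma \ref{power} to $\Delta_\ell s$ and $s^{\otimes\ell}$. For $c>\ell d$ it gives $\Delta_\ell(s^c)=(s^c)^{\otimes\ell}$. So $s^c$ is cyclically group-like, as well as group-like, and Proposition \ref{phi}(3) applies. This proves (1).

\subsubsection*{Arbitrary self-equivalences:} It remains to find a power of $\sigma$ with a homological section. The idea here is that of \cite{Kam} and \cite[Theorem C]{GL}. Let $g$ be the order of the group of linear automorphisms of $H_*(\Omega X)$. Conjugation by $t$ is such an automorphism, so $t^g$ is central in $H_*(\Omega Y)$. The filtration by the $\tau_{\geq j}M_n$ gives a multiplicative spectral sequence
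$$
E_2^{i,j}=H^i(X;H_j(\Omega Y))\Longrightarrow\bigoplus_nH^{i-j}(X;M_n),
$$
with rows $0\leq j\leq d$ and differentials of bidegree $(k,k-1)$ on $E_k$. If a central element $y\in E_2^{0,0}$ survives to $E_k$, then $d_k(y^\ell)=\ell y^{\ell-1}d_k(y)=0$. Hence $t^{g\ell^d}$ survives to $E_{d+2}=E_\infty$, and $P_{g\ell^d}$ has a homological section. By (1) we can take $\nu=g\ell^dc$ for any power $c>\ell d$ of $\ell$.
\end{proof}

\section{Cohomology rings of finite Chevalley groups}

Let $G$ be a split connected reductive group over $\Z$ of rank $r\geq1$ and dimension $d$. Let $K\subset G(\C)$ be its standard compact form, $T$ the standard maximal torus of $K$, $N$ its normalizer and $W=N/T$. We write $T[m]$ for the $m$-torsion of $T$. The integral points of the normalizer of the split torus form a finite subgroup $N(\Z)\subset N$, which is an extension of $W$ by $T[2]$ \cite{Ti}.

Let $X$ be the $\ell$-completion of $BK$. It is simply connected, and the maps $BK\to X$, $K\to\Omega X$ and $\LL BK\to\LL X$ induce isomorphisms in homology. We use the following known results; see also the introductions of \cite{GL,Kam}.

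\begin{theorem}\label{known}
\begin{enumerate}
\item \textup{(\cite{JMO})} The unstable Adams operations define a homomorphism $q\mapsto\psi^q$ from $\Z_\ell^\times$ to the group of homotopy classes of self-equivalences of $X$.
\item \textup{(\cite[Theorem 12.2]{Fr}, \cite[Theorem 1.4]{FM})} For a prime $p\neq\ell$ there is a map $\beta: BG(\overline{\F}_p)\to X$ under which, for each power $q$ of $p$, the $q$-th power Frobenius corresponds to $\psi^q$. It induces a homology isomorphism $BG(\F_q)\to X^{h\psi^q}$ over $X$.
\item \textup{(\cite{DZ})} For a finite $\ell$-group $S$, the homotopy classes of maps $BS\to X$ correspond to the conjugacy classes of homomorphisms $S\to K$. In particular they are finite in number.
\end{enumerate}
\end{theorem}

The map $\beta$ is constructed by comparing the \'etale homotopy types of $BG$ over $\overline\F_p$, over the Witt vectors $\mathcal O$ of $\overline\F_p$, and over $\C$, using an embedding $\mathcal O\subset\C$. Consequently, for a finite subgroup $S\subset G(\mathcal O)$, the composite $BS\to BG(\overline\F_p)\to X$ is homotopic to the map induced by $S\subset G(\C)$.

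We need a homological section of $X^{h\psi^q}$ under a small congruence. The main point is that the class $\delta(1)$ of a torus is represented by polynomial cochains, and that these are periodic modulo $\ell$.

\begin{lemma}\label{torus}
Let $\Lambda$ be a lattice of rank $r$ with an action of a finite group $W$, and let $o$ be the determinant character with values in $\kk$. Let $b>r$ be a power of $\ell$. There is a class in $H^r((\Lambda/b\Lambda)\rtimes W;o)$ whose pullback to $\Lambda$ generates $H^r(\Lambda)$.
\end{lemma}

\begin{proof}
The space $B(\Lambda\rtimes W)$ is a bundle over $BW$ with fibre the torus $(\Lambda\otimes\R)/\Lambda$. Let $\omega\in H^r(\Lambda\rtimes W;o)$ be the class dual to the zero section, that is, the pullback of $\delta(1)$ along $x\mapsto(x,0)$. It restricts to a generator on the fibre. We show that $\omega$ is pulled back from $(\Lambda/b\Lambda)\rtimes W$.

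For a group $A$ with a $W$-action let $I(A)\subset\kk[A]$ be the augmentation ideal, and let $C(A)$ be the reduced bar complex, with $C_j(A)=I(A)^{\otimes j}$. Then
$$
H^*(A\rtimes W;o)=\Ext^*_{\kk W}(C(A),o).
$$
Write $I=I(\Lambda)$, and let $\Fil^mC(\Lambda)$ be the sum of the $I^{m_1}\otimes\dots\otimes I^{m_j}$ with all $m_i\geq1$ and $\sum m_i\geq m$. These are $W$-stable subcomplexes. Put $\overline C=C(\Lambda)/\Fil^{r+1}$.

The associated graded complex of $C(\Lambda)$ is the bar complex of $\Sym(\Lambda\otimes\kk)$. Its homology in weight $m$ is the $m$-th exterior power of $\Lambda\otimes\kk$, placed in degree $m$. If $g_1,\dots,g_r$ is a basis of $\Lambda$, written multiplicatively, consider the chains
$$
\sum_{\pi\in S_m}\operatorname{sgn}(\pi)\,[g_{i_{\pi(1)}}-1|\cdots|g_{i_{\pi(m)}}-1]\in\Fil^m,\qquad i_1<\dots<i_m .
$$
They are cycles. They give a basis of $H_*(\Lambda)$, and also a basis of the homology of the associated graded complex. So the spectral sequence of the finite filtration on $\overline C$ degenerates, and $C(\Lambda)\to\overline C$ is a quasi-isomorphism.

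The kernel of $\kk[\Lambda]\to\kk[\Lambda/b\Lambda]$ is generated by the elements $g^b-1=(g-1)^b$, which lie in $I^{r+1}$. Hence the quasi-isomorphism factors $W$-equivariantly as
$$
C(\Lambda)\longrightarrow C(\Lambda/b\Lambda)\longrightarrow\overline C .
$$
Applying $\Ext^r_{\kk W}(-,o)$, we see that $H^r((\Lambda/b\Lambda)\rtimes W;o)\to H^r(\Lambda\rtimes W;o)$ is onto.
\end{proof}

\begin{proposition}\label{exist}
Let $b>r$ be a power of $\ell$. For every $q\in1+2b\Z_\ell$ the map $X^{h\psi^q}\to X$ has a homological section.
\end{proposition}

\begin{proof}
Let $F=T[2b]\cdot N(\Z)\subset N$ and let $S$ be a Sylow $\ell$-subgroup of $F$. We first show that each map in
$$
BS\longrightarrow BF\longrightarrow BN\longrightarrow BK\longrightarrow X
$$
has a homological section. The last one has $\kk$-acyclic fibre. The fibres $F/S$ and $K/N$ have Euler characteristics $[F:S]$ and $1$. So Proposition \ref{basic} applies to these three maps.

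The fibre of $BF\to BN$ is the torus $N/F=T/T[2b]$, and the orientation system is the determinant character $o$ of $W$. Let $\Lambda$ be the fundamental group of this torus, regarded as a lattice in the Lie algebra of $T$. The homomorphism $\Lambda\to F$ is the exponential map onto $T[2b]$, and it identifies $\Lambda/b\Lambda$ with $T[2b]/T[2]$. Since $N(\Z)/T[2]=W$, we have
$$
F/T[2]=(\Lambda/b\Lambda)\rtimes W .
$$
Lemma \ref{torus} therefore gives a class in $H^r(BF;o)$ which restricts to a generator on the fibre. A multiple of it is a homological section by Example 2. By Proposition \ref{basic}(1), the composite $\iota:BS\to X$ has a homological section.

By Proposition \ref{basic}(2) it now suffices to lift $\iota$ to $X^{h\psi^q}$, that is, to show that $\psi^q\iota\simeq\iota$. The units $q$ with this property form a subgroup $U\subset\Z_\ell^\times$. It has finite index by Theorem \ref{known}(3), so it is open. Choose a prime $p$ congruent to $1+2b$ modulo the integer $2b\ell$. Then $p$ topologically generates $1+2b\Z_\ell$; for $\ell=2$ note that $2b\geq4$. As $\Z_p$ contains the $2b$-th roots of unity, $S$ lies in $G(\Z_p)\subset G(\mathcal O)$. Its reduction lies in $G(\F_p)$ and is fixed by the Frobenius. By Theorem \ref{known}(2) and the property of $\beta$ stated after it, $p\in U$. Hence $1+2b\Z_\ell\subset U$.
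\end{proof}

\begin{theorem}\label{main}
Let $G$ be a split connected reductive group over $\Z$ of rank $r\geq 1$ and dimension $d$, with compact form $K$. Let $b$, $c$ and $c'$ be the least powers of $\ell$ greater than $r$, $2d$ and $\ell d$. For a prime power $q$ there is an isomorphism
$$
H^*(G(\F_q);\F_\ell)\cong H^*(\LL BK;\F_\ell)
$$
\begin{enumerate}
\item of $H^*(BK)$-modules if $q\equiv1\bmod 2b$;
\item of $H^*(BK)$-algebras if $q\equiv1\bmod 2bc$;
\item of $H^*(BK)$-algebras, commuting with the Steenrod operations, if $q\equiv1\bmod 2bc'$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{known}(2) we must compare $X^{h\psi^q}$ with $\LL X$. Part (1) follows from Propositions \ref{exist} and \ref{phi}(1). Every element of $1+2bc\Z_\ell$ is the $c$-th power of an element $q_0\in1+2b\Z_\ell$. By Proposition \ref{exist}, Theorem \ref{general}(1) applies to $\sigma=\psi^{q_0}$, and $\sigma^c\simeq\psi^q$. This proves (2). The same argument with $c'$ proves (3).
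\end{proof}

\begin{remark}
For $E_8$ we obtain a ring isomorphism when $q-1$ is divisible by $2^{14}$, $3^8$ or $5^6$, for $\ell=2$, $3$ or $5$ respectively.
\end{remark}

\begin{remark}
Let $\tau$ be a twisting of order prime to $\ell$, and write $q=\zeta q'$ in $\Z_\ell^\times$, with $\zeta^{\ell-1}=1$ and $q'\equiv1\bmod\ell$. By the untwisting theorem \cite[Theorem 1.4]{GL}, the $\ell$-completed classifying space of ${}^\tau G(q)$ is equivalent to $(X')^{h\psi^{q'}}$, where $X'$ is the classifying space of a connected $\ell$-compact group depending only on $G$, $\tau$ and $\zeta$. The $\nu$-th powers form an open subgroup of $\Z_\ell^\times$. So Theorem \ref{general}(2) shows that $H^*({}^\tau G(q))\cong H^*(\LL X')$, as algebras with Steenrod operations, whenever $q'$ is close enough to $1$.
\end{remark}

\section{Growth of the modulus}

In this section we show that the modulus in Theorem \ref{main} has to grow with the rank. Let $h\geq2$, $n=\ell^h$ and $G=SL_n/\mu_\ell$. The rank is $n-1$, so Theorem \ref{main}(1) applies when $q\equiv1\bmod 2n$.

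\begin{theorem}\label{lower}
Let $G=SL_n/\mu_\ell$ and $K=SU(n)/\mu_\ell$. If $q\equiv1\bmod\ell$ and $q\not\equiv1\bmod n/\ell$, then $H^*(G(\F_q))$ and $H^*(\LL BK)$ are not isomorphic as graded vector spaces.
\end{theorem}

\begin{proof}
We compare the Poincar\'e series at a root of unity. Write $\overline G=G(\overline\F_q)$ and let $Z=\mu_n/\mu_\ell$ be its center. Put
$$
e=n+1,\qquad J=\F_{n^2}\rtimes\mu_e,\qquad\omega=\exp(2\pi i/e).
$$
Let $\xi=\omega$ if $\ell=2$, and $\xi=\exp(\pi i/e)$ if $\ell$ is odd. The order of $\ell$ modulo $e$ is $2h$: it divides $2h$, and $\ell^j<e$ for $j\leq h$. For a finite group $H$ let $\Pi_H(z)$ be the Poincar\'e series of $H^*(H)$, which is a rational function. Call an automorphism of order $e$ \emph{free} if its nontrivial powers fix only the identity element.

\subsubsection*{Step 1. Heisenberg subgroups:} Let $E\neq1$ be an elementary abelian $\ell$-subgroup of $\overline G$, and let $w\in\overline G$ normalize $E$ and induce a free automorphism of order $e$. We claim that $|E|=n^2$, that $w$ acts irreducibly on $E$, and that
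\begin{equation}\label{cent}
C_{\overline G}(E)=\{g\in\overline G:[g,E]\subset Z\}=E\times Z .
\end{equation}

Commutators of lifts to $SL_n$ define a $w$-invariant alternating form on $E$ with values in $\mu_\ell$. Let $R$ be its radical. The preimage $\widetilde R\subset SL_n$ is an abelian $\ell$-group, so the natural representation is a sum of characters of $\widetilde R$. They all restrict to the identity on $\mu_\ell$. The characters with this property form an affine space over the dual of $R$, on which $w$ acts affinely. Since $w$ is free on $E$, this action has one fixed point, and all other orbits have $e$ elements. The characters that occur form a $w$-stable set with at most $n<e$ elements, so only one occurs. Hence $R\subset Z$. Then $R$ is fixed by $w$, and $R=1$.

So the form is nondegenerate, $E\cap Z=1$, and the preimage $\widetilde E$ is extraspecial. Each irreducible constituent of the natural representation of $\widetilde E$ has dimension $|E|^{1/2}$, so $|E|\leq n^2$. On the other hand, every nontrivial $w$-stable subgroup of $E$ has order $\equiv1\bmod e$, hence order at least $\ell^{2h}=n^2$. Thus $|E|=n^2$, $w$ acts irreducibly on $E$, and $\widetilde E$ acts irreducibly on the natural representation.

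If $[g,E]\subset Z$, then taking commutators with a lift of $g$ defines a homomorphism $E\to\mu_\ell$. By nondegeneracy the same homomorphism is defined by some $y\in E$. Schur's lemma gives $y^{-1}g\in Z$, which proves \eqref{cent}.

In particular $w^e$ is an $\ell$-element. After replacing $w$ by its $\ell'$-part, we have $E\rtimes\langle w\rangle\cong J$.

\subsubsection*{Step 2. The group $J$ embeds in $\overline G$:} Choose an $\F_\ell$-linear form $\lambda$ on $\F_{n^2}$ which is nonzero on $\{x:x^n=-x\}$. Define a group $\widetilde E=\F_{n^2}\times\F_\ell$ by
$$
(x,a)(y,a')=(x+y,\;a+a'+\lambda(xy^n)).
$$
Its commutator form $\lambda(xy^n-x^ny)$ is nondegenerate, so it is extraspecial. The group $\mu_e$ acts on it through the first coordinate. Let $\rho$ be the irreducible representation over $\overline\F_q$ with a given faithful central character. It has dimension $n$ and is unique, so a generator of $\mu_e$ acts through conjugation by a matrix $w$, which we may take in $SL_n$. The character $\det\rho$ is $\mu_e$-invariant and factors through $\F_{n^2}$, so it is trivial. Step 1 now applies to the images of $\rho(\widetilde E)$ and $w$ in $\overline G$.

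\subsubsection*{Step 3. Hypoelementary overgroups:} A finite group is \emph{hypoelementary} if it has a normal $\ell$-subgroup with cyclic quotient of order prime to $\ell$. We claim that if such a group $H\subset\overline G$ contains a copy $J'=E\rtimes\langle w\rangle$ of $J$, then
\begin{equation}\label{hypo}
H=J'\times(H\cap Z).
\end{equation}
Since $J$ is generated by $\ell'$-elements, $J'$ is then the only copy of $J$ in $H$.

Let $V$ be the normal Sylow $\ell$-subgroup of $H$. Put $C=E\times Z$ and $V_0=V\cap C$. As $E\subset V_0$, we have $V_0Z=C$. So the $\ell$-group $N_V(V_0)$ acts on $C/Z\cong E$, with a nonzero subspace of fixed vectors. This subspace is $w$-stable, because $w$ normalizes $N_V(V_0)$. Hence it is all of $C/Z$. By \eqref{cent} we get $N_V(V_0)=V_0$, and therefore $V=V_0$.

Now $H$ acts on $C/Z$ with kernel $V$ and preserves the commutator form. The cyclic group $H/V$ contains $w$, so it lies in the multiplicative group of the field $\F_\ell[w]\cong\F_{n^2}$. The adjoint of $w$ for the form is $w^{-1}=w^n$. So the adjoint of any $y\in\F_\ell[w]$ is $y^n$, and $y$ preserves the form only if $y^e=1$. Hence $H/V=\langle w\rangle$, which proves \eqref{hypo}.

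\subsubsection*{Step 4. Poles:} We claim that $\Pi_J$ has a pole at $\xi$, and that a finite subgroup $H\subset\overline G$ contains a copy of $J$ whenever $\Pi_H$ has a pole at $\xi$.

By Molien's formula, $\Pi_J=\frac1e\sum_{j\in\Z/e}R_j$, where
$$
R_j(z)=\prod_{k=0}^{2h-1}\frac{1+\omega^{j\ell^k}z}{1-\omega^{j\ell^k}z^2}\quad(\ell\text{ odd}),\qquad
R_j(z)=\prod_{k=0}^{2h-1}\frac1{1-\omega^{j2^k}z}\quad(\ell=2).
$$
A denominator vanishes at $\xi$ exactly when $-j$ is a power of $\ell$ modulo $e$. The functions $R_j$ for these $j$ are all equal. For odd $\ell$ their numerator is nonzero at $\xi$, because $e$ is even and $\xi^e=-1$. So $\Pi_J$ has a pole at $\xi$.

For the second claim let $A=H^{\mathrm{even}}(H)$, weighted by half the degree, if $\ell$ is odd. If $\ell=2$ let $A=H^*(H)$, weighted by the degree. Choose finitely many homogeneous generators of $A$ of positive weight, and let $f_1,\dots,f_m$ be those whose weight is not divisible by $e$. If $A/(f_1,\dots,f_m)$ is finite dimensional, then $H^*(H)$ is a finite module over $\kk[f_1,\dots,f_m]$. In that case $\Pi_H(z)\prod_k(1-z^{\deg f_k})$ is a polynomial, and $\Pi_H$ is regular at $\xi$.

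So if there is a pole, the $f_k$ have a common zero other than the origin in the variety of $A$ over $\overline\F_\ell$. This point is fixed by a scalar $\zeta\in\overline\F_\ell$ of order $e$. By Quillen's stratification theorem (\cite{Q71}, \cite[II, \S5.6]{Ben}), it is the image of a vector $x\in E\otimes\overline\F_\ell$, where $E\neq1$ is an elementary abelian $\ell$-subgroup of $H$ and $x$ lies in no hyperplane defined over $\F_\ell$. Moreover two such vectors have the same image only if they are conjugate under $N_H(E)$. Thus $wx=\zeta x$ for some $w\in N_H(E)$. Evaluation at $x$ embeds the dual of $E$ in $\overline\F_\ell$ and turns $w$ into multiplication by $\zeta$. So $w$ induces a free automorphism of order $e$, and Step 1 gives a copy of $J$ in $H$.

\subsubsection*{Step 5. Induction:} Let $\Gamma=G(\F_q)$, for any $q\equiv1\bmod\ell$. The group $Z_\Gamma=Z\cap\Gamma$ is a nontrivial cyclic $\ell$-group of order $\gcd(q-1,n/\ell)$. Let $\mathcal J$ be the set of subgroups of $\Gamma$ isomorphic to $J$. In the rational Burnside ring of $\Gamma$ consider
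$$
y=[\Gamma/\Gamma]-\sum_{J'\in\mathcal J/\Gamma}\frac{[\Gamma/J'Z_\Gamma]}{[N_\Gamma(J'):J'Z_\Gamma]} .
$$
By Step 3, $y$ has fixed point number $0$ at every hypoelementary subgroup containing a member of $\mathcal J$. The remaining hypoelementary subgroups form a family $\mathcal H$ closed under conjugation and passage to subgroups. As the table of marks is triangular, there is a rational combination $y'$ of the $[\Gamma/H]$, $H\in\mathcal H$, with the same fixed point numbers as $y$ on $\mathcal H$. Then $y$ and $y'$ have the same fixed point numbers at all hypoelementary subgroups.

By Conlon's theorem \cite[I, \S5.5]{Ben}, two finite $\Gamma$-sets with equal fixed point numbers at all hypoelementary subgroups have isomorphic permutation modules over $\kk$. We clear denominators, apply $H^*(\Gamma;-)$ and use Shapiro's lemma. By Step 4 the terms of $y'$ are regular at $\xi$. Also $\Pi_{J'Z_\Gamma}(z)=\Pi_J(z)/(1-z)$. So, modulo functions regular at $\xi$,
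\begin{equation}\label{pole}
\Pi_\Gamma(z)\equiv\frac{|\mathcal J|\,|J|\,|Z_\Gamma|}{|\Gamma|}\cdot\frac{\Pi_J(z)}{1-z}.
\end{equation}

\subsubsection*{Step 6. Counting:} Let $\varphi$ be the Frobenius of $\overline G$, and let $s(q)$ be the number of $\varphi$-stable conjugacy classes of embeddings $J\to\overline G$. By \eqref{cent}, each embedding has centralizer $Z$. By Lang's theorem each stable class contains a $\varphi$-fixed embedding. The fixed embeddings in that class then correspond to
$$
\{g\in\overline G:g^{-1}\varphi(g)\in Z\}/Z,
$$
which has $|\Gamma|$ elements, again by Lang's theorem. Hence $s(q)$ is finite and $|\mathcal J|=s(q)|\Gamma|/|\Aut J|$. The coefficient in \eqref{pole} is therefore
$$
\kappa(q)=s(q)\,\gcd(q-1,n/\ell)\,\frac{|J|}{|\Aut J|}.
$$

Now let $q$ be as in the theorem. By Step 2 there is a power $q_1$ of $q$ with $q_1\equiv1\bmod 2n$ and $s(q_1)>0$. We have $s(q)\leq s(q_1)$, and $\gcd(q-1,n/\ell)<n/\ell=\gcd(q_1-1,n/\ell)$. So $\kappa(q)<\kappa(q_1)$, and $\Pi_{G(\F_q)}-\Pi_{G(\F_{q_1})}$ has a pole at $\xi$. By The\-o\-rem~\ref{main}(1), $\Pi_{G(\F_{q_1})}$ is the Poincar\'e series of $\LL BK$.
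\end{proof}

\begin{remark}
Let $m(r)$ be the least power of $\ell$ such that \eqref{tez} is a ring isomorphism for all $G$ of rank at most $r$ and all prime powers $q\equiv1\bmod m(r)$. Since $d\leq4r^2$, Theorem \ref{main}(2) gives $m(r)\leq16\ell^2r^3$. For $r\geq\ell^3-1$, let $n$ be the largest power of $\ell$ with $n\leq r+1$. Theorem \ref{lower} and Dirichlet's theorem give $m(r)\geq n/\ell>r/\ell^2$. For the additive isomorphism the same lower bound holds, and the upper bound is $2\ell r$.
\end{remark}

\appendix

\section{Conventions for local systems}

\begin{enumerate}
\item \textbf{Local systems:} $D(X)$ is the $\infty$-category of functors from $X$ to the derived category of $\kk$, with the pointwise tensor product. Equalities of morphisms are taken in its homotopy category, and $H^j(X;M)=[\one,M[j]]$. Equivalences are detected on fibres.

\item \textbf{Fibrewise chains:} For $p:P\to X$ we put $M(P)=p_!\one$, where $p_!$ is left adjoint to pullback. The functor $M$ takes fibre products over $X$ to tensor products. We have $H^j(P)=[M(P),\one[j]]$, with cup product $f\cup g=(f\otimes g)\Delta$. The ring $H^*(X)$ acts by composition.

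\item \textbf{Holonomy:} For connected $X$, taking the fibre at a point identifies $D(X)$ with the derived category of $C_*(\Omega X)$-modules. The unit corresponds to the trivial module.

\item \textbf{Truncation:} $\tau_{\geq j}M$ is the pointwise cover of $M$ with homology in degrees $\geq j$. A tensor product $\tau_{\geq i}M\otimes\tau_{\geq j}M'$ has homology in degrees $\geq i+j$. A morphism $\tau_{\geq j}M\to H_j(M')[j]$ is determined by its effect on $H_j$. Hence, if $f:M\to M'$ is zero on $H_j$, its restriction to $\tau_{\geq j}M$ lifts to $\tau_{\geq j+1}M'$.

\item \textbf{Cyclic powers:} $M\mapsto M^{\otimes\ell}$ is a symmetric monoidal functor $D(X)\to D(X\times BC_\ell)$. In the source of $\Delta_\ell$ the system $M(P)$ is pulled back from $X$. For $f\in H^j(P)$, the class $f^{\otimes\ell}\Delta_\ell\in H^{j\ell}(P\times BC_\ell)$ is the total power of $f$. Up to universal nonzero constants, its K\"unneth components are the $Sq^if$ for $\ell=2$, and the $P^if$ and $\beta P^if$ for odd $\ell$ \cite[Chapter VII]{SE}. The Bockstein is among them.

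\item \textbf{Duality:} For a bundle $p$ of closed $m$-manifolds, $M(P)\simeq p_*o[m]$, where $p_*$ is right adjoint to pullback. Under this equivalence $\epsilon$ induces integration along the fibre.
\end{enumerate}

\end{document}
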